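\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cU}{{\cal U}}
\newcommand{\ra}{\rightarrow}
\newcommand{\eop}{\hspace*{\fill} $\Box$}

\begin{document}

\begin{center}
{\LARGE\bf Belyi Theory modulo $N$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\section*{Introduction}

By Belyi's Theorem \cite{Be1}, a compact Riemann surface can be defined over $\bar\QQ$ precisely when it covers the sphere with at most three branch points or, equivalently, when it is uniformized by a subgroup of finite index in a triangle group. K\"ock and Singerman \cite{KS} carried this over to Klein surfaces and extended triangle groups, and the one case they left open was settled by K\"ock and Lau \cite{KL}. These theorems do not say which triangle groups are needed, that is, which ramification indices have to occur. This matters when covers are reduced modulo a prime $p$, where one wants indices prime to $p$ (see for instance \cite{Ra}). Belyi's algorithm replaces an algebraic point by the critical values of its minimal polynomial, and in general it creates points of index~2 each time it does so.

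The aim of this paper is to show that the ramification can be made trivial modulo any given positive integer $N$. We prove:

{\em Every compact Riemann surface defined over $\bar\QQ$ admits a Belyi map all of whose ramification indices are congruent to $1$ modulo $N$.}

In particular, every curve over $\bar\QQ$ has a Belyi map with only odd indices, and any finite set of primes can be avoided at once. For even $N$ such a map determines a theta characteristic, and we show that every theta characteristic arises in this way.

For Klein surfaces there is exactly one obstruction. Call a compact connected Klein surface $S$ {\em exceptional} if $N$ is even and $S$ is a non-orientable surface without boundary of odd Euler characteristic. If $S$ is not exceptional, we prove the equivalence of the following statements. If $S$ is exceptional, (ii) and (iii) never hold.

{\em (i) $S$ can be defined over $\bar\QQ\cap\RR$.

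(ii) $S$ admits a Belyi map all of whose ramification indices are congruent to $1$ modulo~$N$.

(iii) $S$ is isomorphic to the quotient of the upper half plane by a subgroup of finite index in an extended triangle group whose periods are finite and prime to $N$.}

The closest earlier result is the recent theorem of Buonerba \cite{Bu} that every curve over a number field has a Belyi map with indices in $\{1,2,3,4,12\}$. This avoids all primes $p\ge 5$. Covers with odd indices were studied by Serre \cite{Se}, Mestre \cite{Me}, Fried, Klassen and Kopeliovich \cite{FKK} and Schr\"oer \cite{Sc}. Artebani and Pirola \cite{AP} constructed them on every compact Riemann surface, with many branch points. In characteristic~2, odd covers with three branch points exist on every curve over $\bar{\mathbb F}_2$ by Sugiyama and Yasuda \cite{SY}; these lift to characteristic~0, but not to a prescribed curve. We know of no earlier proof of our theorem even for $N=2$. Unlike \cite{Bu}, we obtain no upper bound for the indices, and our maps are in general defined over a larger number field than the curve.

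Section~1 deals with rational points, using the function from Belyi's second proof \cite{Be2}. Section~2 contains our replacement for the minimal polynomial: we make given points into simple poles of a function with differential $A^N dx/P^2$. The vanishing of the residues is a linear condition on the {\em multiplicities} of the zeros of $A$, and it satisfies a local-global principle. The local condition can fail at the primes dividing $N$. In Section~3 we remove this obstruction by passing through suitable towers of number fields. Section~4 treats Riemann and Klein surfaces, and Section~5 translates the result into the language of triangle groups.

\section*{\S 1 Rational points and an imaginary quadratic point}

In this section we contract finite sets of rational points to $\{0,1,\infty\}$, and we show how to get rid of the points of one particular imaginary quadratic field.

We fix a positive integer $N$ for the whole paper and regard $\bar\QQ$ as a subfield of $\CC$. A {\em real number field} is a number field contained in $\RR$; it need not be totally real. For a rational function $f$ and a finite set $\Sigma\subset\PP^1(\bar\QQ)$ we write $f[\Sigma]$ for the union of $f(\Sigma)$ and the set of critical values of $f$. Thus $(g\circ f)[\Sigma]\subseteq g[f[\Sigma]]$.

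{\bf (1.1) Definition.} (a) A non-constant holomorphic map between compact Riemann surfaces is {\em unramified modulo $N$} if all its ramification indices are congruent to 1 modulo~$N$. A rational function is {\em admissible} if it is unramified modulo $N$ and has coefficients in $\bar\QQ\cap\RR$.\\
(b) Let $k$ be a real number field. A finite set $\Sigma\subset\PP^1(\bar\QQ)$ {\em descends to $k$} if $f[\Sigma]\subset\PP^1(k)$ for some admissible $f$. A number field $L$ {\em descends to $k$} if every finite subset of $\PP^1(L)$ does.

Compositions of admissible functions are admissible. Hence, if $\Sigma$ descends to $k'$ and $k'$ descends to $k$, then $\Sigma$ descends to $k$.

For rational numbers $a,b$ and a positive integer $M$, the congruence $a\equiv b \bmod M$ means that $a-b\in M\ZZ_p$ for all primes $p\mid M$.

{\bf (1.2) Lemma.} {\em Let $a_1<\dots<a_{2r}$ be rational numbers, let $Q=\prod(u-a_i)$ and let $M,m_1,\dots,m_{2r}$ be positive integers. Suppose that there is a rational $\varepsilon>0$ with
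\[\varepsilon/Q'(a_i)\equiv(-1)^i m_i \bmod M \qquad\text{for all } i.\]
Then there is an $F\in\QQ(u)$ whose zeros and poles are the $a_i$, whose index at $a_i$ is congruent to $m_i$ modulo $M$, which takes the value $1$ at $\infty$ with index $2r-1$, and which is unramified elsewhere.}

{\em Proof.} Choose a positive integer $e\equiv1\bmod M$ such that all $n_i:=e\varepsilon/Q'(a_i)$ are integers. The sign of $n_i$ is $(-1)^i$, so $|n_i|\equiv m_i \bmod M$. As in \cite{Be2} we put $F=\prod(u-a_i)^{n_i}$. Then $dF/F=e\varepsilon\,du/Q$. This differential has no zero in $\CC$ and vanishes to order $2r-2$ at $\infty$. In particular $\sum n_i=0$ and $F(\infty)=1$. \eop

We produce such configurations by doubling points. Let $b_1,\dots,b_r$ be distinct rational numbers, let $Q_0=\prod(u-b_j)$ and let $w_1,\dots,w_r$ be positive integers. Put
\[b_j'=b_j+\frac{\varepsilon}{w_j\,Q_0'(b_j)^2},\qquad Q=\prod_j(u-b_j)(u-b_j').\]
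Then $\varepsilon/Q'(b_j)$ and $\varepsilon/Q'(b_j')$ are rational functions of $\varepsilon$ with values $-w_j$ and $w_j$ at $\varepsilon=0$. So if $\varepsilon>0$ is sufficiently small in $\QQ_p$ for all $p\mid M$, we have
\begin{equation}\label{double}
\varepsilon/Q'(b_j)\equiv-w_j,\qquad \varepsilon/Q'(b_j')\equiv w_j \bmod M.
\end{equation}

{\bf (1.3) Proposition.} {\em For every finite set $\Sigma\subset\PP^1(\QQ)$ there is an admissible $F$ with $F[\Sigma]\subseteq\{0,1,\infty\}$.}

{\em Proof.} After applying a M\"obius transformation and adding points we may assume that $\Sigma=\{b_1<\dots<b_r\}\subset\QQ$ with $r\equiv1\bmod N$. Take $M=N$ and all $w_j=1$, and choose $\varepsilon$ small in $\RR$ as well, so that $b_1<b_1'<b_2<\dots<b_r'$. Now apply Lemma~(1.2). \eop

{\bf (1.4) Proposition.} {\em There are an imaginary quadratic number $\theta$ and an admissible $f\in\QQ(x)$ with $f[\{\theta\}]\subset\PP^1(\QQ)$.}

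{\em Proof.} Take $M=2N$, $r=N+1$, $w_1=1$ and $w_2=\dots=w_r=2$. Once $\varepsilon$ is fixed, the congruences (\ref{double}) persist when the $2r$ points are moved slightly in $\QQ_p$ for all $p\mid M$. By weak approximation we may therefore give these points any order on the real line. We arrange them as $a_1<\dots<a_{2r}$ with the $b_j$ in odd positions, the $b_j'$ in even positions, $a_1=b_1$ and $a_{2r}=b_1'$. Let $F$ be given by Lemma~(1.2), and define a double cover $u=\pi(x)$ by
\[x^2=\frac{u-a_1}{u-a_{2r}}.\]
It is branched over $a_1$ and $a_{2r}$, and $\pi(\pm1)=\infty$. All zeros and poles of $F\circ\pi$ have even order, and $F(\pi(1))=1$. So $F\circ\pi=f^2$ with $f\in\QQ(x)$.

The index of $f$ at $0$ or $\infty$ equals that of $F$ at $a_1$ or $a_{2r}$. Its index above any other $a_i$ is half of a number congruent to 2 modulo $2N$. Its index at $\pm1$ is $2N+1$, and it is unramified elsewhere. Thus $f$ is admissible, with critical values in $\{0,\infty,1,-1\}$. Since $a_1<a_2<a_{2r}$, a point $\theta\in\pi^{-1}(a_2)$ is imaginary quadratic, and $f(\theta)\in\{0,\infty\}$. \eop

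We keep this number $\theta$ from now on.

{\bf (1.5) Lemma.} {\em Let $k$ be a real number field and let $\alpha$ have degree $2$ or $3$ over $k$. Suppose that $f[\{\alpha\}]\subset\PP^1(k)$ for some admissible $f\in k(x)$. Then $k(\alpha)$ descends to $k$ by means of functions in $k(x)$. In particular this holds for $k(\theta)$.}

{\em Proof.} Let $\Sigma\subset\PP^1(k(\alpha))$ be finite and let $\beta\in\Sigma$ be a point outside $\PP^1(k)$. The numbers $1,\alpha,\beta,\alpha\beta$ are linearly dependent over $k$, so $\alpha=\mu(\beta)$ for some $\mu\in{\rm PGL}_2(k)$. The set $(f\circ\mu)[\Sigma]$ lies in $\PP^1(k(\alpha))$ and has fewer points outside $\PP^1(k)$ than $\Sigma$. We conclude by induction. \eop

\section*{\S 2 Admissible functions with prescribed poles}

The object of this section is to send the roots of a polynomial to rational points by an admissible function whose critical values have small degree; see Proposition~(2.4).

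Let $k$ be a real number field, let $P\in k[x]$ be monic and separable of degree $s\ge1$, and put $R=k[x]/(P)$. For $A\in k[x]$ prime to $P$ we define
\[\lambda(A)=A'/A\in R,\]
so that $\lambda(AB)=\lambda(A)+\lambda(B)$. The residue of $A\,dx/P^2$ at a root $\beta$ of $P$ is $(A'P'-AP'')(\beta)/P'(\beta)^3$. Therefore
\begin{equation}\label{exact}
A\,dx/P^2 \text{ is the differential of an element of } k(x) \iff \lambda(A)=\lambda(P').
\end{equation}
Fix an integer $d\ge1$. Let $\cA_d$ be the set of those $A\in k[x]$ prime to $P$ each of whose roots has degree at most $d$ over $k$ or lies in $k(\theta)$. We put $\Lambda_d=\lambda(\cA_d)$, an additive submonoid of $R$. For a place $v$ of $k$ we write $R_v=k_v[x]/(P)$.

{\bf (2.1) Lemma.} {\em $\Lambda_d$ is a subgroup of $R$ which spans $R$ over $\QQ$.}

{\em Proof.} Let $\varphi=\sum\varphi_v$ be an $\RR$-linear form on $R\otimes_\QQ\RR=\prod_{v\mid\infty}R_v$ which is non-negative on $\Lambda_d$. We show that each $\varphi_v$ is zero.

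If $v$ is complex, we apply $\varphi$ to $\lambda(x-a)$, where $a\in k$ tends to a given $z\in\CC$ at $v$ and to $\infty$ at the other infinite places. This gives $\varphi_v(1/(x-z))\ge0$. If $v$ is real, the place of $k(\theta)$ above it is complex. Using $\lambda((x-a)(x-\bar a))$ with $a\in k(\theta)$ in the same way, we get $\varphi_v(1/(x-z)+1/(x-\bar z))\ge0$. In both cases the inequality reads
\[{\rm Re}\sum_\beta\frac{c_\beta}{\beta-z}\ge0\qquad\text{for all } z\in\CC \text{ with } P(z)\ne0.\]
Here $\beta$ runs over the complex roots of $P$ at $v$, and the constants $c_\beta$ all vanish only if $\varphi_v=0$. The real part of a rational function takes negative values near any pole, so $\varphi_v=0$.

It follows that the convex cone generated by $\Lambda_d$ is all of $R\otimes\RR$. In particular $\Lambda_d$ spans $R$. For $y\in\Lambda_d$, the element $-y$ is a non-negative combination of linearly independent elements of $\Lambda_d$, and the coefficients are then rational. So $-ny\in\Lambda_d$ for some $n\ge1$, and $-y=(n-1)y-ny\in\Lambda_d$. \eop

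{\bf (2.2) Lemma.} {\em Let $\Lambda$ be a subgroup of $R$ which spans $R$ over $\QQ$. Then its closure in $R\otimes\QQ_p$ is open for every prime $p$. An element of $R$ which lies in all these closures lies in~$\Lambda$.}

{\em Proof.} Let $\Lambda_0\subseteq\Lambda$ be a lattice of full rank. The closure of $\Lambda$ is the open subgroup $\Lambda+(\Lambda_0\otimes\ZZ_p)$. If $y\in R$ lies in it, then $ny\in\Lambda$ for some $n$ prime to $p$. If this holds for all~$p$, the ideal $\{n\in\ZZ: ny\in\Lambda\}$ is the unit ideal. \eop

For a finite place $v$ of $k$, let $W_v$ be the closed subgroup of $R_v$ generated by the elements $2/(x-a)$ with $a\in k_v$ and $P(a)\ne0$. We say that $P$ is {\em unobstructed at $v$} if $\lambda(P')\in W_v$.

{\bf (2.3) Lemma.} {\em The polynomial $P$ is unobstructed at $v$ in each of the following cases.\\
(a) $\lambda(P')=2\lambda(B)$ for some $B$ prime to $P$ which splits into linear factors over $k_v$.\\
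(b) $v\nmid2$ and $P'$ splits into linear factors over $k_v$.\\
(c) $P$ splits into linear factors over $k_v$.}

{\em Proof.} Case (a) is clear, and so is (b), because $W_v$ is a $\ZZ_p$-module for the prime $p$ below~$v$. In case (c), let $b$ be a root of $P$ and let $t\in k_v$. As $y\ra\infty$ in $k_v$, the element
\begin{equation}\label{diff}
\frac1{x-b+\frac1{y+t}}-\frac1{x-b+\frac1y}
\end{equation}
has the constant value $t$ at $b$, while its values at the other roots tend to $0$. Hence $W_v=R_v$. \eop

{\bf (2.4) Proposition.} {\em Suppose that $\lambda(P')\in\Lambda_d$ and that $P$ is unobstructed at every place $v\mid N$. Then there is an admissible $f\in k(x)$ which maps the roots of $P$ into $\PP^1(k)$ and whose critical values have degree at most $d$ over $k$.}

{\em Proof.} We first add some rational poles. We claim that there are distinct $b_1,\dots,b_h\in k$, none of them a root of $P$, such that
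\begin{equation}\label{poles}
\lambda(P')+2\sum_{i=1}^h\lambda(x-b_i)\in N\Lambda_d\qquad\text{and}\qquad s+h\equiv0\bmod N.
\end{equation}
The finite sums $2\sum_j\lambda(x-a_j)$ with $a_j\in k$, repetitions being allowed, are dense in $\prod_{v\mid N}W_v$. Indeed, $-1$ is a $p$-adic limit of positive integers, and an element of $k$ can be chosen close to a given point at one place and close to $\infty$ at the others. Take such a sum very close to $\lambda(P')$. For each $j$ let $N-1$ of the $b_i$ be very close to $a_j$ at all $v\mid N$. Add further $b_i$ very close to $\infty$ at these places until $N$ divides $s+h$. The element in (\ref{poles}) is then as close as we wish to $2N\sum_j\lambda(x-a_j)$. So it lies in the $p$-adic closure of $N\Lambda_d$ for all $p\mid N$, this closure being open. It also lies in $\Lambda_d$, which has the same $p$-adic closure as $N\Lambda_d$ for $p\nmid N$. The claim now follows from Lemma~(2.2).

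Put $\tilde P=P\cdot\prod(x-b_i)$, and define $\tilde R=R\times k^h$, $\tilde\lambda$, $\tilde\cA_d$ and $\tilde\Lambda_d$ using $\tilde P$ in place of $P$. We next show that
\begin{equation}\label{product}
\tilde\Lambda_d=\Lambda_d\times k^h.
\end{equation}
The inclusion from left to right is obvious. Let $p$ be any prime. Apply (\ref{diff}) with $b=b_i$ and $t,y\in k$, where $y\ra\infty$ at all places above $p$. This shows that the $p$-adic closure of the group $\tilde\Lambda_d$ contains $0\times k^h$. If $A\in\cA_d$, then $A(x+c)\in\tilde\cA_d$ for all but finitely many $c\in k$, so the projection of $\tilde\Lambda_d$ to $R$ is $p$-adically dense in $\Lambda_d$. The closure of $\tilde\Lambda_d$, being open, therefore contains $\Lambda_d\times k^h$. Lemma~(2.2) gives (\ref{product}).

The component of $\tilde\lambda(\tilde P')$ in $R$ is the element in (\ref{poles}). By (\ref{product}) there is thus an $A\in\tilde\cA_d$ with $\tilde\lambda(\tilde P')=N\tilde\lambda(A)$. As $\tilde\Lambda_d$ is a group, $\tilde\lambda$ vanishes on some non-constant element of $\tilde\cA_d$, so we may assume that $N\deg A\ge2(s+h)$. By (\ref{exact}) there is a $g\in k(x)$ with
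\[dg=\frac{A^N}{\tilde P^2}\,dx.\]
This function has simple poles at the roots of $\tilde P$ and a pole of order $N\deg A-2(s+h)+1$ at $\infty$. It has index $Nm+1$ at a root of $A$ of multiplicity $m$ and is unramified elsewhere. So $g$ is admissible, and each of its finite critical values has degree at most $d$ over $k$ or lies in $k(\theta)$. We obtain $f$ by composing $g$ with an admissible function in $k(x)$ which makes the latter values descend to $k$ (Lemma~(1.5)). \eop

\section*{\S 3 Descent of algebraic points}

In this section we prove that every finite set of algebraic points descends to $\QQ$. Proposition~(2.4) does not give this directly. For example, $x^2-2$ is obstructed at the prime 2, because there $\lambda(P')=1/\sqrt2$ while $W_2$ consists of 2-adic integers. Quadratic points are in fact the hardest case, and we begin with them.

Throughout, $k$ is a real number field. Valuations $v\mid2$ are normalized by $v(2)=1$, so that $1+u$ is a square in $k_v$ whenever $v(u)>2$.

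{\bf (3.1) Lemma.} {\em The following fields descend to $k$.\\
(a) $k(\sqrt a)$, if $a\in k$ is a square in $k_v$ for all $v\mid2$.\\
(b) $k(\sqrt[3]a)$, for $a\in k$ and its real cube root.\\
(c) $k(\sqrt{1+w})$, if $w\in k$ satisfies $w>-\frac12$ and $v(w)>\frac43$ for all $v\mid2$.}

{\em Proof.} We may assume that the extension is non-trivial. Each time we use Proposition~(2.4) with $d=1$, followed by Lemma~(1.5).\\
(a) Take $P=x^2-a$ and use parts (b) and (c) of Lemma~(2.3).\\
(b) Take $P=x^3-a$. Then $\lambda(P')=2\lambda(x)$, and Lemma~(2.3)(a) applies.\\
(c) Put $X=1+w$ and define $Y$ by
\[Y^2=X(X^2+6X-3)=(2+3w)^2+w^3.\]
The right hand side is positive. It is a square in $k_v$ for $v\mid2$, because $v(2+3w)=1$ and $v(w^3)>4$. By (a), the real field $k_1=k(Y)$ descends to $k$. So it suffices to show that $k_1(\sqrt X)$ descends to $k_1$, and we may assume that $\sqrt X\notin k_1$. For a suitable $t\in k_1$ we have
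\[P:=(x^2+Yx-3X)\Bigl(x^2+\frac{3Y}{X^2}\,x+\frac9X\Bigr)=x^4-tx^3+18x^2-27.\]
The first factor has discriminant $X(X+3)^2$, so its roots generate $k_1(\sqrt X)$. In particular $t\ne\pm8$, since otherwise $P=(x\mp3)^3(x\pm1)$. Hence $P$ is prime to $B:=x(x^2-9)$. The identity
\[d\Bigl(\frac{x^3}P\Bigr)=-\frac{B^2}{P^2}\,dx\]
now shows that $P$ is separable and, by (\ref{exact}), that $\lambda(P')=2\lambda(B)$. Again Lemma~(2.3)(a) applies. \eop

The quartics in this proof are the fibres of the Latt\`es map induced by doubling on an elliptic curve with $j=0$, taken modulo an automorphism of order 3. Part (c) only gives extensions with mild ramification at 2. However, a tower of such extensions absorbs any quadratic extension of the 2-adic completions. This is an elementary instance of the behaviour of deeply ramified fields \cite{CG}.

{\bf (3.2) Proposition.} {\em For every $a\in k^\times$, the field $k(\sqrt a)$ descends to $k$.}

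{\em Proof.} We may at any time replace $k$ by a real extension which descends to $k$. By Lemma~(3.1)(a), it suffices to reach in this way a field in which $a$ is a square at all $v\mid2$. Using Lemma~(3.1)(b) twice, we first arrange that $2^{1/9}\in k$.

Suppose that $c\in k$ and $\varepsilon\in k^\times$ satisfy $v(c)-2v(\varepsilon)>-\frac23$ for all $v\mid2$. After multiplying $\varepsilon$ by a large odd integer, which changes none of these valuations, we can apply Lemma~(3.1)(c) to $w=4c/\varepsilon^2$. So we may adjoin a root $z$ of
\begin{equation}\label{quad}
z^2+\varepsilon z=c.
\end{equation}
We do this first with $c=a$ and with $\varepsilon$ chosen so that $\frac29\le v(\varepsilon)-\frac12v(a)<\frac13$ for all $v\mid2$. This is possible because the value groups contain $\frac19\ZZ$. Then $v(z)=\frac12v(a)$ and $a=z^2(1+\varepsilon/z)$. Thus the following statement holds for $j=1$:

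$(*_j)$\quad $a\in(1+c)\,k^{\times2}$ for some $c\in k$ with $v(c)\ge 2j/9$ for all $v\mid2$.

Suppose that $(*_j)$ holds with $1\le j\le6$. We solve (\ref{quad}) with $v(\varepsilon)=(j+2)/9$ for all $v\mid2$, which is allowed since $v(c)-2v(\varepsilon)\ge-\frac49$. Then $v(z)\ge j/9$, so $1+z$ is a unit at $v$, and
\[1+c=(1+z)^2+(\varepsilon-2)z,\qquad v((\varepsilon-2)z)\ge(2j+2)/9.\]
This gives $(*_{j+1})$. We thus arrive at $(*_7)$, where $v(c)\ge\frac{14}9>\frac43$. Finally choose a positive $w\in k$ so close to $c$ at all $v\mid2$ that $v(w-c)>2$. By Lemma~(3.1)(c) we may adjoin $\sqrt{1+w}$. Then $1+c$, and hence $a$, is a square at all $v\mid2$. \eop

For points of higher degree we need two more lemmas. The first is the observation underlying Mestre's construction in \cite{Me}.

{\bf (3.3) Lemma.} {\em If $P\in k[x]$ is irreducible of odd degree $s$, then $\lambda(P')=2\lambda(B)$ for some non-zero $B\in k[x]$ of degree less than $s$.}

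{\em Proof.} We have to show that the linear map $B\mapsto 2P'B'-P''B \bmod P$ on polynomials of degree less than $s$ is singular, and this can be checked over $\CC$. Write $B/P=\sum_i y_i/(x-\beta_i)$. Computing the constant term of $B/P$ at $\beta_i$ in two ways, we get
\[\frac{(2P'B'-P''B)(\beta_i)}{2P'(\beta_i)^2}=\sum_{j\ne i}\frac{y_j}{\beta_i-\beta_j}.\]
The matrix on the right is skew-symmetric of odd size, hence singular. \eop

{\bf (3.4) Lemma.} {\em Let $B\in k[x]$ be non-zero. There is a tower $k=k_0\subseteq\dots\subseteq k_m$ of real number fields, the degree of each step being a prime at most $\deg B$, such that $B$ splits into linear factors over the completion of $k_m$ at every place dividing $N$.}

{\em Proof.} Galois groups of $p$-adic fields are solvable. So for each $v\mid N$ the splitting field of $B$ over $k_v$ is the top of a chain $k_v=E_{v,0}\subseteq\dots\subseteq E_{v,m}$ whose steps have prime degrees at most $\deg B$. By inserting trivial steps we may assume that $m$ is independent of $v$ and that for each $j$ exactly one $v$ has a non-trivial $j$-th step, say of degree $\ell_j$.

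Suppose that for each $v\mid N$ all completions of $k_{j-1}$ above $v$ are isomorphic to $E_{v,j-1}$. Over each of them choose a monic separable polynomial of degree $\ell_j$ which defines $E_{v,j}$ if the step is non-trivial and which splits otherwise. Approximate all these by one monic polynomial over $k_{j-1}$ having a real root, and adjoin that root to obtain $k_j$. By Krasner's Lemma, all completions of $k_j$ above $v$ are isomorphic to $E_{v,j}$. \eop

{\bf (3.5) Theorem.} {\em For every finite set $\Sigma\subset\PP^1(\bar\QQ)$ there is an admissible function $f$ with $f[\Sigma]\subseteq\{0,1,\infty\}$.}

{\em Proof.} By Proposition~(1.3) it suffices to show that $\Sigma$ descends to $\QQ$. We prove by induction on $s$ that, for every real number field $k$, a finite set $\Sigma$ of points of degree at most $s$ over $k$ descends to $k$.

This is trivial for $s=1$. If $s=2$, then $\Sigma\subset\PP^1(k'(\sqrt{-1}))$, where $k'$ is obtained from $k$ by successive real quadratic extensions, and Proposition~(3.2) applies to each step.

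Let $s\ge3$. Call a field $k'$ {\em small} if it is reached from $k$ by a tower of real number fields whose steps have degree less than $s$. By the induction hypothesis, small fields descend to~$k$. Suppose that all points of $\Sigma$ have degree at most $s$ over a small field $k'$, and that one of them has degree exactly $s$, with minimal polynomial $P$. If $s$ is odd, let $B$ be as in Lemma~(3.3). If $s$ is even, let $B=P$. In both cases every prime not exceeding $\deg B$ is less than $s$. So Lemma~(3.4) gives a small field $k''\supseteq k'$ over which $B$ splits at all places dividing $N$. By part (a) or (c) of Lemma~(2.3), $P$ is unobstructed at these places. Moreover $\lambda(P')\in\Lambda_{s-1}$, because $P'$ has degree $s-1$.

Proposition~(2.4) now provides an admissible $f\in k''(x)$ which sends the roots of $P$ into $\PP^1(k'')$ and whose critical values have degree less than $s$ over $k''$. All points of $f[\Sigma]$ have degree at most $s$ over $k''$, and the number of points of degree $s$ has dropped. After finitely many such steps all points have degree less than $s$ over a small field. They descend to that field by the induction hypothesis, and hence to $k$. \eop

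\section*{\S 4 Belyi's Theorem modulo $N$ for Riemann and Klein surfaces}

In this section we construct a function which is unramified modulo $N$ on any compact Riemann surface, with no control of its branch points, and then apply Theorem~(3.5).

Let $X$ be a compact connected Riemann surface of genus $g$. If $\sigma$ is an antiholomorphic involution of $X$, we call a meromorphic function or differential $\eta$ {\em real} if $\sigma^*\eta=\bar\eta$. The components of the fixed point set of $\sigma$ are called {\em ovals}. If all ramification indices of a function $f$ are odd, the divisor of $df$ is divisible by 2. The class of $\frac12{\rm div}(df)$ is then the {\em theta characteristic of $f$} (see \cite{Se}).

We will use the theorems of Mergelyan and Runge in the following form (see \cite{Bi} and \cite{Ro}). Let $D\subset X$ be finite, and let $\cG\subset X\backslash D$ be a finite graph with smooth edges such that every component of $X\backslash\cG$ meets $D$. Then every continuous function on $\cG$ is a uniform limit of meromorphic functions on $X$ with poles only in $D$. The method by which we remove periods goes back to Gunning and Narasimhan \cite{GN}.

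{\bf (4.1) Proposition.} {\em (a) There is a meromorphic function on $X$ which is unramified modulo $N$. If $N$ is even, its theta characteristic can be prescribed.\\
(b) Let $\sigma$ be an antiholomorphic involution of $X$. There is a real function on $X$ which is unramified modulo $N$ if and only if $\sigma$ has a fixed point, or $g$ is odd, or $N$ is odd.}

{\em Proof.} We begin with (b). Suppose that $\sigma$ has no fixed point, that $N$ is even and that $f$ is real, unramified modulo $N$ and of degree $n$. Since $\sigma$ acts freely on the fibre over a real regular value, $n$ is even. The ramification points come in pairs, so the total ramification $2g-2+2n$ is divisible by 4. Hence $g$ is odd.

Conversely, under any of the three conditions there is a $\sigma$-invariant finite set $D$ with at least three points which meets every oval and satisfies $\#D\equiv1-g\bmod N$. Call a meromorphic function {\em regular} if it has poles only in $D$.

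We first construct a real differential $\omega$, holomorphic on $X\backslash D$, with
\begin{equation}\label{omega}
{\rm div}(\omega)\equiv-2D\bmod N.
\end{equation}
Let $K_X$ be the divisor of a real differential. It has even degree on each oval, because a real 1-form changes sign an even number of times along a circle. Pick $q\in X$. The $\sigma$-invariant divisor
\[E=K_X+2D-(g-1+\#D)(q+\sigma q)\]
has degree 0, and even degree on each oval. By moving the points on each oval together we deform it to a divisor $B+\sigma B$ with $\deg B=0$, and this can in turn be deformed to $0$ through $\sigma$-invariant divisors. So the class of $E$ lies in the identity component of the group of $\sigma$-fixed points of the Jacobian. This component is a real torus, so the class has the form $2Ny=N(y+\sigma y)$. It follows that $K_X+2D$ is linearly equivalent to $N(C+\sigma C)$ for some divisor $C$. A suitable scalar multiple of a differential with divisor $N(C+\sigma C)-2D$ is real. Multiplying it by the $N$-th power of a real regular function which vanishes to high order at its poles outside $D$, we obtain $\omega$.

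The surface $X/\langle\sigma\rangle$ has a cell decomposition whose set of vertices is the image of $D$. We lift it to $X$ and let $\cG$ be a $\sigma$-invariant dual graph, subdivided at the points where it crosses the original edges. Each component of $X\backslash\cG$ is a disc containing exactly one point of $D$. So $\cG$ is a deformation retract of $X\backslash D$. Moreover $\sigma$ permutes the edges of $\cG$ freely. Let $e_1,\dots,e_m$ represent the orbits. On $e_j$ choose continuous functions $\varphi_j,\psi_j$ with disjoint supports in the interior of $e_j$ such that
\[\int_{e_j}\varphi_j^N\omega=1,\qquad\int_{e_j}\psi_j^N\omega=-1.\]
For $t\in\CC^m$ let $H_t$ be the continuous function on $\cG$ which equals $\varphi_j+t_j\psi_j$ on $e_j$ and satisfies $H_t\circ\sigma=\bar H_t$. The map
\[t\longmapsto\Bigl(\int_{e_j}H_t^N\omega\Bigr)_j=(1-t_j^N)_j\]
has a non-degenerate zero at $(1,\dots,1)$. In real coordinates $\tau_1,\dots,\tau_{2m}$ on $\CC^m$ we have $H_t=h_0+\sum_l\tau_lh_l$, where $h_l\circ\sigma=\bar h_l$ for $0\le l\le 2m$.

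Approximate each $h_l$ uniformly on $\cG$ by a regular function, which we may take to be real by averaging. To the approximation of $h_0$ add a small multiple of a real regular function whose poles at all points of $D$ have much higher order than those of the approximations. If the errors are small, the perturbed map still has a zero. This gives a real regular function $h$, with a pole of high order at each point of $D$, such that the integral of $h^N\omega$ over every $e_j$ is zero. By symmetry the same holds over $\sigma(e_j)$. Hence $h^N\omega=df$ for a meromorphic function $f$, which becomes real after adding a constant.

By (\ref{omega}), the order of $df$ at a point outside $D$ is divisible by $N$. At a point of $D$, the function $f$ has a pole of some order $e$ with $-e-1\equiv-2\bmod N$. Thus $f$ is unramified modulo $N$.

For (a), choose $D$ with $\#D\ge3$ and $\#D\equiv1-g\bmod N$, and let $\Theta$ be a divisor such that $2\Theta$ is canonical. Since the Jacobian is divisible, $\Theta+D$ is equivalent to $NC$ for some divisor~$C$. We start from a differential with divisor $2NC-2D$ and argue as above, omitting all references to $\sigma$. The resulting $df$ is the product of this differential and an $N$-th power. So for even $N$ the divisor $\frac12{\rm div}(df)$ is equivalent to $NC-D$, and hence to $\Theta$. \eop

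{\bf (4.2) Theorem (Belyi's Theorem modulo $N$).} {\em A compact connected Riemann surface $X$ can be defined over $\bar\QQ$ if and only if there is a meromorphic function $\beta$ on $X$ whose critical values lie in $\{0,1,\infty\}$ and all of whose ramification indices are congruent to $1$ modulo $N$. If $N$ is even, every theta characteristic of such a surface belongs to some such $\beta$.}

{\em Proof.} The if-part is contained in Belyi's Theorem. Let $X$ be defined over $\bar\QQ$. Consider the functions of a given degree which are unramified modulo $N$ and, if $N$ is even, have a given theta characteristic. They form a constructible subset, defined over $\bar\QQ$, of the variety of all maps $X\ra\PP^1$ of that degree. By Proposition~(4.1)(a) this subset is non-empty for some degree, so it contains a function $f_0$ defined over $\bar\QQ$. Apply Theorem~(3.5) to the set of critical values of $f_0$ and put $\beta=f\circ f_0$. If $N$ is even, the derivative of $f$ is a square in $\CC(x)$, so $\beta$ and $f_0$ have the same theta characteristic. \eop

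Let $S$ be a compact connected Klein surface with complex double $S^{\rm c}$, and let $\Delta$ be the quotient of the Riemann sphere $\hat\CC$ by complex conjugation. Following \cite{KS}, we call a morphism $\beta:S\ra\Delta$ a {\em Belyi map} if $\beta^{\rm c}:S^{\rm c}\ra\hat\CC$ has at most three critical values on each component. By the ramification indices of $\beta$ we mean those of $\beta^{\rm c}$. Recall that $S$ is {\em exceptional} if $N$ is even and $S$ is non-orientable, has empty boundary and has odd Euler characteristic.

{\bf (4.3) Theorem (Belyi's Theorem modulo $N$ for Klein surfaces).} {\em The Klein surface $S$ admits a Belyi map all of whose ramification indices are congruent to $1$ modulo $N$ if and only if $S$ can be defined over $\bar\QQ\cap\RR$ and is not exceptional. The critical values can then be taken to lie in $\{0,1,\infty\}$.}

{\em Proof.} A Klein surface with a Belyi map can be defined over $\bar\QQ\cap\RR$, by Theorem~(2.6) of \cite{KS} and by \cite{KL}. If $S$ is orientable with empty boundary, it comes from a Riemann surface, and this surface is defined over $\bar\QQ$ if $S$ is defined over $\bar\QQ\cap\RR$ (Lemma~(2.2) of \cite{KS}). We then compose the function from Theorem~(4.2) with the projection $\hat\CC\ra\Delta$.

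Otherwise $X=S^{\rm c}$ is connected, $S=X/\langle\sigma\rangle$, and morphisms $S\ra\Delta$ correspond to real functions on $X$. The Euler characteristic of $S$ is $1-g$. So the condition in Proposition~(4.1)(b) fails exactly when $S$ is exceptional. Suppose that it holds and that $S$ is defined over $\bar\QQ\cap\RR$. The constructible set of functions of a suitable degree which are unramified modulo $N$ is then defined over the real closed field $\bar\QQ\cap\RR$ and has a point over~$\RR$. By Tarski's principle it has a point $f_0$ over $\bar\QQ\cap\RR$. Apply Theorem~(3.5) to the critical values of $f_0$. Since admissible functions have real coefficients, $f\circ f_0$ is again real. \eop

\section*{\S 5 Triangle groups with periods prime to $N$}

It remains to prove the equivalence with statement (iii) of the introduction.

Let $\Gamma^*(l_0,l_1,l_\infty)$ be the extended triangle group generated by the reflections in the sides of a triangle with angles $\pi/l_0,\pi/l_1,\pi/l_\infty$ in the upper half plane $\cU$, the periods $l_i$ being finite. Let $\Gamma(l_0,l_1,l_\infty)$ be its subgroup of holomorphic elements. The quotient map $j:\cU\ra\hat\CC$ for this subgroup has indices $l_0,l_1,l_\infty$ above $0,1,\infty$, and the reflections induce complex conjugation on $\hat\CC$ (Lemma~(3.5) of \cite{KS}).

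{\bf (5.1) Theorem.} {\em For a compact connected Klein surface $S$ the following statements are equivalent.

(a) $S$ can be defined over $\bar\QQ\cap\RR$ and is not exceptional.

(b) $S\cong\cU/K$ for a subgroup $K$ of finite index in $\Gamma^*(l,l,l)$, for some $l\equiv1\bmod N$.

(c) $S\cong\cU/K$ for a subgroup $K$ of finite index in an extended triangle group whose periods are finite and prime to $N$.}

{\em Proof.} Assume (a) and let $\beta$ be given by Theorem~(4.3). Its ramification indices have a common multiple $l>3$ with $l\equiv1\bmod N$. Let $X$ be a component of $S^{\rm c}$. The monodromy of $\beta^{\rm c}|_X$ factors through $\Gamma=\Gamma(l,l,l)$. Hence $j=\beta^{\rm c}\circ\pi$, where $\pi:\cU\ra X$ is the quotient map for a subgroup $H$ of finite index in $\Gamma$, and every holomorphic lift of $j$ to $X$ has the form $\pi\gamma$ with $\gamma\in\Gamma$. If $S$ is orientable with empty boundary, we take $K=H$. Otherwise $S=X/\langle\sigma\rangle$. For a reflection $r\in\Gamma^*(l,l,l)$, the map $\sigma\pi r$ is a holomorphic lift of $j$. So $\sigma\pi=\pi\gamma r$ for some $\gamma\in\Gamma$, and we take $K=\langle H,\gamma r\rangle$. This proves (b), which clearly implies (c).

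Assume (c). Then $j$ induces a Belyi map on $S$ whose indices divide the periods. So $S$ can be defined over $\bar\QQ\cap\RR$ by \cite{KS} and \cite{KL}. If $N$ is even, these indices are odd, and Theorem~(4.3) with $N=2$ shows that $S$ is not exceptional. \eop

\end{document}
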